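\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\neu}[1]{\par\vspace{1.5ex}{\bf (#1)}\quad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CV}{\mathcal V}
\newcommand{\CB}{\mathcal B}
\newcommand{\VV}{\mathbb V}
\newcommand{\D}{\mathfrak D}
\newcommand{\m}{\mathfrak m}
\newcommand{\jj}{\mathfrak j}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\tilde M}
\newcommand{\spann}{\operatorname{span}}
\newcommand{\qed}{\hfill$\Box$\par}

\begin{document}
\title{The versal deformation of a toric Gorenstein singularity over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a lattice polytope $Q$ we attach a formal scheme $\CM$ over $\Z$. It carries the versal deformation of the toric Gorenstein singularity $Y$ of $Q$ over every field, in equal as well as in mixed characteristic. The singularity need not be isolated.

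If the edges of $Q$ are primitive, then $\CM$ is cut out by an integral form of Altmann's equations, one system for each 2-face, evaluated on recursively given power series. Neither the higher terms of these series nor the hypothesis on the edges can be dropped.
\end{abstract}

\tableofcontents

\section{Introduction}

\neu{1.1}
A lattice polytope $Q$ of dimension $n\geq2$, placed at height one, spans a cone whose toric variety $Y$ is Gorenstein. Altmann \cite{Al} found the versal deformation of $Y$ when the singularity is isolated and the ground field is $\C$. Only polygons with primitive edges $d^1,\dots,d^q$ give something non-trivial, and the base space is defined by the power sums $\sum_it_i^jd^i=0$ ($j\geq1$), modulo the diagonal.

This answer depends on both hypotheses. In characteristic $p$ the power sums define the wrong scheme, even set-theoretically, and singularities that are rigid over $\C$ start to deform, cf.\ (9.1). If $Y$ is not isolated, then $T^1_Y$ is usually spread over infinitely many multidegrees, and these interact.

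\neu{1.2}
In characteristic zero, Altmann's construction has been extended to other single degrees, and to the multiples of one degree, by Altmann and Kastner \cite{AK}, by Altmann, Constantinescu and Filip \cite{ACF}, and by Filip \cite{F1,F3}. For threefolds, Filip \cite{F2} combines different degrees into families over smooth bases, guided by a conjecture of \cite{CFP}. Filip and Zalar \cite{FZ} show that terminal toric Gorenstein singularities of dimension at most four are unobstructed over $\C$.

In positive and mixed characteristic, Liedtke, Martin and Matsumoto \cite{LMM} computed the deformation spaces of isolated linearly reductive quotient singularities of dimension at least three. This covers those isolated $Y$ for which $Q$ is a simplex.

\neu{1.3}
Our aim is a description that is valid over $\Z$ and for every $Q$. Let $k$ be any field and $\Lambda$ a complete local noetherian ring with residue field $k$, for instance $k$ itself or a ring of Witt vectors. Deformations are taken over local Artin $\Lambda$-algebras with residue field $k$. A family is {\em versal} if the map from its base to the deformation functor is formally smooth, and {\em miniversal} if this map is also bijective on tangent spaces. Base spaces may have infinite dimension, as in \cite[Appendix C]{CHP}.

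Let $t$ be the monomial that cuts out the toric boundary of $Y$. In \S2 we define a formal scheme $\CM$ over $\Z$, and in \S4 a flat family over it.

{\bf Theorem A:} {\em Let $Q$ be any lattice polytope of dimension $n\geq2$. For all $k$ and $\Lambda$, the family over $\CM$ is the miniversal deformation of the pair $(Y,t)$. Setting certain coordinates equal to zero, cf.\ (5.1), gives the miniversal deformation of $Y$.}

Suppose now that all edges are primitive, i.e.\ that $Y$ is smooth in codimension two. This is the class of polytopes considered throughout \cite{Al}. For a 2-face $\eps$, let $\eps_ed^e$ be its cyclically oriented edge vectors. We define the {\em Minkowski scheme} $\CM^0(\eps)$ over $\Z$ by the identity
\[
\prod_{e\subset\eps}(1-t_e/t)^{\eps_ed^e}=1
\tag{M}
\]
of power series in $1/t$. Identities with vector exponents are meant to hold after pairing the exponents with each integral linear form. Over $\Q$, the logarithm of (M) gives Altmann's power sums.

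Let $\VV$ be the linear space of all tuples $a=(a_e)$ of functions on the toric strata $Z_e\subset Y$ such that $\sum_e\eps_ed^e\otimes a_e$ vanishes on $Z_\eps$ for every $\eps$.

{\bf Theorem B:} {\em Let $Q$ have primitive edges. For each 2-face $\eps$ and each edge $e\subset\eps$ there is a function
\[
\beta_{\eps,e}(a)=a_e|_{Z_\eps}+(\text{terms of order}\geq2\text{ in }a)
\]
on the open orbit of $Z_\eps$, whose coefficients are integral power series in $a$, such that
\[
\CM\;\cong\;\{a\in\VV\mid(\beta_{\eps,e}(a))_{e\subset\eps}\text{ satisfies {\rm(M)} for every 2-face }\eps\}
\]
as formal schemes over $\Z$.}

So the faces of dimension at least three contribute no equations, in any characteristic. In \S8 we draw three consequences.
\begin{itemize}
\item Altmann's theorem holds over $\Z$ once the power sums are replaced by (M).
\item There is a criterion for the base space to be smooth. It shows that terminal toric Gorenstein singularities are unobstructed in every dimension and every characteristic, including mixed characteristic.
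\item For a class of non-isolated fourfolds, the base is a product of arc spaces of Minkowski schemes.
\end{itemize}
One might hope to take $\beta_{\eps,e}=a_e|_{Z_\eps}$, or to detect all obstructions on the 2-faces for arbitrary edges. Both hopes are disproved in \S9. We do not determine the irreducible components of $\CM$ for non-isolated $Y$.

\neu{1.4}
Our main tool is scattering. The algorithm of (3.4) is that of Kontsevich and Soibelman \cite{KS}; for higher dimensions see \cite{GS}, \cite{GHKK} and \cite[Theorem 5.6]{AG}. Slabs, their multiplicative balancing condition, and the idea of regluing toric charts by wall crossings come from Gross and Siebert \cite{GS}. The multiplicative shape of (M) is already implicit in \cite[(2.4), (3.4)]{Al}. The linear part of the computation in \S6 is a \v Cech calculation of the kind used in \cite{IV}.

Over $\Z$ there are no logarithms or exponentials, and in characteristic $p$ preserving a volume form is too weak a condition to control products of wall crossings. The factorization (2.2) and Lemma (3.1) replace these tools. We prove everything we need about scattering. The prism over a hexagon is introduced as an example in \S2 and taken up again in \S9.

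\section{The scattering scheme of a lattice polytope}

\neu{2.1}
Let $N=\Z^n$ with dual lattice $M$, and let $Q\subset N_\R$ be an $n$-dimensional lattice polytope. Denote by $\tM=M\oplus\Z$ the lattice of integral affine functions $r$ on $N$, and by $\bar r\in M$ the linear part of $r$. The constant function $1$ is called $R^*$, and $t:=\chi^{R^*}$. For a face $G$ put
\[
S_G:=\{r\in\tM\mid r\geq0\text{ on }G\},\qquad G^\perp:=\{r\in\tM\mid r=0\text{ on }G\}.
\]
Then $Y=\operatorname{Spec}k[S_Q]$, with open subsets $U_G=\operatorname{Spec}k[S_G]$.

For $p\in M_\R$ let $Q_p$ be the face on which $p$ is minimal. The cones $\tau_G:=\{p\mid G\subseteq Q_p\}$ form the normal fan. For $m\in M$ let $z_m:=\chi^r$, where $\bar r=m$ and $\min_Qr=0$. The $z_m$ with $m\in\tau_G$ span the coordinate ring $k[\tau_G]$ of the stratum $Z_G$. Restriction to $Z_G$ is written $|_G$.

We orient each edge $e=[v,v']$ and write $v'-v=\ell(e)\,d^e$ with $d^e$ primitive. For a 2-face $\eps$, the signs $\eps_e$ turn its edges into a cycle.

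We will use two facts from convexity. First, the vertices with $r<0$ span a connected or empty subgraph of the 1-skeleton. Second, let $v_0\in Q_p$ and $v\in Q_{p-\lambda\bar r}$ with $\lambda>0$. Then $0\leq\langle v-v_0,p\rangle\leq\lambda\langle v-v_0,\bar r\rangle$, and hence
\[
r(v)\geq r(v_0),\quad\text{with equality only if }v_0\in Q_{p-\lambda\bar r}.
\tag{C}
\]

\neu{2.2}
A {\em test ring} is a commutative ring $A$ with a nilpotent ideal $\m$. An ideal $I\subseteq\m$ is {\em small} if $\m I=0$. The letter $I$ always denotes a small ideal, and inductions run along the powers of $\m$.

Every $f\in1+\m[\tM]$ is, in a unique way, a finite product
\[
f=\prod_{r\in\tM}\bigl(1-c_r(f)\,\chi^r\bigr),\qquad c_r(f)\in\m .
\]
Indeed, changing $c_r$ by $c\in I$ changes the product by $-c\chi^r$. The same argument applies to $1+\m[P]$ for any subsemigroup $P$. Hence $1+\m[\tM]$ is the direct sum of the groups $1+\m[P]$, where $P$ runs through $\{0\}$ and the open rays of $\tM$.

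For any union $C$ of such sets $P$, the expression
\[
[f]_C:=\prod_{r\in C}\bigl(1-c_r(f)\,\chi^r\bigr)
\]
is therefore multiplicative in $f$. If $C$ is a cone in $M_\R$, we take the product over all $r$ with $\bar r\in C$. For primitive $r$ we have $c_r(ff')=c_r(f)+c_r(f')$.

\neu{2.3}
{\bf Definition:} {\em Let $\CV(A)$ be the set of tuples $u=(u_e)$ with $u_e\in1+t^{-1}\m[\tau_e][t^{-1}]$ and
\[
\prod_{e\subset\eps}(u_e|_\eps)^{\eps_ed^e}=1\quad\text{for every 2-face }\eps .
\]}
Here $u_e|_\eps=[u_e]_{\tau_\eps}$ is obtained by restricting the coefficient of each power of $t^{-1}$.

\neu{2.4}
Consider a rational fan refining the normal fan. Its cones of codimension $0$, $1$, $2$ are called {\em chambers}, {\em walls}, {\em joints}. For a cone $\kappa$ put $Q_\kappa:=Q_p$ with $p$ in the relative interior. If $\bar r\in\spann\kappa$, then $r$ is constant on $Q_\kappa$. If even $\bar r\in\kappa$, this constant is $\min_Qr$.

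A wall $w$ is a {\em slab} if $Q_w$ is an edge, and then $\ell(w):=\ell(Q_w)$. Otherwise $Q_w$ is a vertex, and $\ell(w):=0$.

A {\em diagram} $\D$ assigns to each wall a function $f_w\in1+\m[\tM]$ whose exponents satisfy $\bar r\in\spann w$. We identify a diagram with its refinements, in which the new walls carry the function $1$.

Put $K:=A[\tM]$. Crossing $w$ from a chamber $\tau$ to a chamber $\tau'$ gives the $A[t^{\pm1}]$-automorphism
\[
\theta_{\tau\tau'}=\theta(\nu_w,f_w):\ \chi^s\mapsto\chi^sf_w^{\langle\nu_w,\bar s\rangle}
\]
of $K$. Here $\nu_w\in N$ is the primitive normal vector that is positive on $\tau'$.

The diagram is {\em consistent} if the product of the crossings around each joint is the identity. The complement of the cones of codimension $\geq3$ is simply connected. So consistency means that there are $A[t^{\pm1}]$-automorphisms $g_\tau\equiv1\bmod\m$ with
\[
g_{\tau'}=g_\tau\,\theta_{\tau\tau'} .
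\]
They are unique up to a common left factor.

\neu{2.5}
The $c_r(f_w)$ with $\bar r\in w$ are the {\em incoming coefficients} of $\D$. We say that $\D$ {\em starts from} $u$ if $[f_w]_w=[u_e]_w$ for the slabs $w\subseteq\tau_e$, and $[f_w]_w=1$ for all other walls.

{\bf Theorem:} {\em For each $u\in\CV(A)$ there is exactly one consistent diagram $\D(u)$ starting from $u$.}

{\bf Proof:} See (3.5).

{\bf Definition:} {\em A diagram has {\em no poles} if every exponent $r$ of every $f_w$ satisfies $r(Q_w)\geq-\ell(w)$. The {\em scattering scheme} of $Q$ is given by
\[
\CM(A):=\{u\in\CV(A)\mid\D(u)\text{ has no poles}\}.
\]}
By uniqueness, $\D(u)$ is compatible with homomorphisms of test rings. Apply the theorem to the universal $u$ over $\Z$, truncated to finitely many coefficients and to finite order. We see that the coefficients of the wall functions are integral power series in those of $u$. Thus $\CM$ is a closed formal subscheme of $\CV$, defined over $\Z$.

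\neu{2.6}
{\bf Examples:}

(i) Suppose that $u_e\in1+t^{-1}\m[t^{-1}]$ for all $e$. Put $u_e$ on $\tau_e$. All crossings commute, so this is already $\D(u)$. Hence $u\in\CM(A)$ if and only if all $t^{\ell(e)}u_e$ are polynomials. For primitive edges this is (M).

(ii) Let the edges be primitive, and let $\m^2=0$. Take $u_e=1-a_e/t$ with $a_e=\sum_ma_{e,m}z_m$ and $u\in\CV(A)$. Put the factor $1-a_{e,m}z_m/t$ on the cone $\tau_e+\R m$.

For fixed $m$, these cones are the walls of the normal fan of $Q_m$. Hence the diagram is consistent, and it starts from $u$. On a wall $w\subseteq\tau_e+\R m$, the exponent $r$ of $z_m/t$ satisfies $r(Q_w)\geq-1$, with equality exactly if $Q_w=e$. So $u\in\CM(A)$, and on each slab in $\tau_e$ the terms with $r(e)<0$ add up to $-a_e/t$.

(iii) Let $Q_6$ be the hexagon with edges $d^1=(1,0)$, $d^2=(1,1)$, $d^3=(0,1)$ and $d^{i+3}=-d^i$. Let $Q=Q_6\times[0,1]$. Put $x=z_{(0,0,1)}$ and $y=z_{(0,0,-1)}$, so that $xy=t$. The vectors
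\[
\sigma=(1,0,1,0,1,0),\qquad\sigma'=(1,0,0,1,0,0)
\]
satisfy $\sum\sigma_id^i=\sum\sigma'_id^i=0$. They describe a triangle and a segment that are Minkowski summands of $Q_6$.

The slabs fill the plane $p_3=0$ and six vertical half planes. For $\alpha\in\m$, put $1-\alpha/t$ on the plane. Crossing it downwards gives an automorphism $\theta$ with $\theta(y)=y(1-\alpha/t)$. On the upper part of the $i$-th half plane put
\[
f_i=(1-\alpha x/t)^{\sigma_i}\,(1-\alpha\,\theta(y)/t)^{\sigma'_i},
\]
and on its lower part put $\theta^{-1}(f_i)$. This diagram is consistent. It has no poles if $\alpha^3=0$, but in general $f_1$ contains the term $-\alpha^3/t^2$.

\section{Scattering over the integers}

\neu{3.1}
For $\xi_r\in(N\oplus\Z)\otimes I$, almost all zero, let $\xi=\sum_r\chi^r\partial_{\xi_r}$ be the derivation $\chi^s\mapsto\sum_r\langle\xi_r,s\rangle\chi^{r+s}$. The $A$-automorphisms of $K$ that are trivial modulo $I$ are the maps $1+\xi$. They fix $t$ if and only if all $\xi_r$ lie in $N\otimes I$. They are {\em central}, in the sense that they commute with every $A$-automorphism that is trivial modulo $\m$.

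{\bf Lemma:} {\em Let $L\subseteq N$ be a saturated sublattice, and let $W:=L^\perp\subseteq M_\R$. Suppose that a product $\prod_i\theta(\nu_i,f_i)$ of crossings with $\nu_i\in L$ equals $1+\xi$ as above. Then $\xi_r\in(L\cap\bar r^\perp)\otimes I$ for all $r$, and
\[
\prod_i[f_i]_W^{\langle\nu_i,m\rangle}=1+\sum_{\bar r\in W}\langle\xi_r,m\rangle\chi^r\qquad(m\in M).
\]}
{\bf Proof:} Call the left hand side the {\em flux} of the word $\prod_i\theta(\nu_i,f_i)$. Choose a basis $(\nu_{r,i})_i$ of each lattice $L\cap\bar r^\perp$, and a total order on the pairs $(r,i)$. An ordered finite product $\prod\theta(\nu_{r,i},1+c_{r,i}\chi^r)$ will be called a {\em normal word}. We claim that every word has the same product and the same flux as some normal word.

It is enough to show this over $P=\Z[x]/(x)^j$, with one variable for each coefficient of the $f_i-1$. This ring is torsion free. For $\nu\in L\cap\bar r^\perp$ and $\nu'\in L\cap\bar r'^\perp$ we have
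\[
[\chi^r\partial_\nu,\chi^{r'}\partial_{\nu'}]=\chi^{r+r'}\partial_{\nu''},\qquad\nu''=\langle\nu,\bar r'\rangle\nu'-\langle\nu',\bar r\rangle\nu\in L\cap(\bar r+\bar r')^\perp .
\]
So these derivations, with coefficients in $(x)\otimes\Q$, span a nilpotent Lie algebra $\mathfrak g$. It contains the logarithm $\log f\cdot\partial_\nu$ of each crossing, hence the logarithm of each product.

If $\bar r+\bar r'\in W$, then $\nu''=0$. By the Campbell--Hausdorff formula, the part of the logarithm of a product with exponents over $W$ is therefore $\sum_i\log[f_i]_W\,\partial_{\nu_i}$. So over $P$ the flux depends only on the product.

Suppose that a normal word agrees with the given product modulo $(x)^i$. Modulo $(x)^{i+1}$, the two differ by a derivation that comes from $\mathfrak g$ and has integral coefficients. Since $L\cap\bar r^\perp$ is saturated, this derivation can be absorbed into the $c_{r,i}$. The claim follows.

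Now return to $A$, and take a normal word that is trivial modulo $I$. Suppose that all $c_{r,i}$ lie in $I+\m^j$. Then the product is $1+\sum c_{r,i}\chi^r\partial_{\nu_{r,i}}$ modulo $I+\m^{j+1}$. For fixed $r$ the $\nu_{r,i}$ are part of a basis of $N$, so $c_{r,i}\in I+\m^{j+1}$. Hence all $c_{r,i}$ lie in $I$, and $\xi_r=\sum_i\nu_{r,i}\otimes c_{r,i}$. Both assertions follow.\qed

\neu{3.2}
A {\em $q$-cochain} assigns an element of an abelian group to each co-oriented cone of codimension $q$, and changes sign with the co-orientation. Let $\delta$ be the usual coboundary.

{\bf Lemma:} {\em Let $m\in M$. Suppose that a cocycle is supported on cones whose span contains $m$, and that it vanishes on the cones containing $m$. Then it is zero.}

{\bf Proof:} Let $\kappa$ be in the support. Follow the half line $p+\R_{\geq0}m$ from a general point $p\in\kappa$. If it leaves $\kappa$, it does so through the interior of a facet $\kappa_0$ with $m\notin\spann\kappa_0$. Every cone of the support that contains $\kappa_0$ spans $\spann\kappa_0+\R m=\spann\kappa$. By the cocycle condition, the half line continues in another cone of the support. The last cone met in this way contains $m$, a contradiction.\qed

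\neu{3.3}
Let $\D$ be consistent modulo $I$. The product around a co-oriented joint $\jj$ has the form $1+\sum_r\chi^r\partial_{o_r(\jj)}$. We call $o$ the {\em defect} of $\D$.

Lift the $g_\tau$ from $A/I$ to $A[t^{\pm1}]$-automorphisms, and define a 1-cochain $\xi$ by
\[
g_\tau\,\theta_{\tau\tau'}=g_{\tau'}\,(1+\xi_w).
\tag{D}
\]
Centrality gives $o=\delta\xi$, so each $o_r$ is a cocycle. Multiplying $f_w$ by $1+c\chi^r$ with $c\in I$ adds $c\chi^r$ to $f_w$ and $\nu_w\otimes c$ to $\xi_{w,r}$.

We use Lemma (3.1) with $L=N\cap\jj^\perp$ and apply $[\ \,]_\jj$. This yields
\[
\prod_{w\supset\jj}[f_w]_\jj^{\nu_w}=1+\sum_{\bar r\in\jj}o_r(\jj)\chi^r .
\tag{F}
\]

\neu{3.4}
{\bf Proposition:} {\em Let $\D$ be consistent modulo $I$, and suppose that $o_r(\jj)=0$ whenever $\bar r\in\jj$. For each pair $(\jj,r)$ with $o_r(\jj)\neq0$ and $\bar r\notin\spann\jj$, insert a suitable factor $1+c\chi^r$, $c\in I$, on the cone $\jj-\R_{\geq0}\bar r$. Then the diagram becomes consistent, and its incoming coefficients do not change.}

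{\bf Proof:} Let $\nu$ be the primitive normal vector of $\jj-\R_{\geq0}\bar r$. By Lemma (3.1), $o_r(\jj)\in\nu\otimes I$. So we can choose $c$ such that the new factor cancels this defect. The other facets of the new cone have $\bar r$ in their span, and the cone itself does not contain $\bar r$.

Hence, after refining the fan, the new $o_r$ is supported on joints whose span contains $\bar r$. It still vanishes on the joints containing $\bar r$. By Lemma (3.2) it is zero.\qed

\neu{3.5}
{\bf Proof of Theorem (2.5):} Suppose that the diagram is known modulo $I$. Lift its coefficients $c_r(f_w)$ so that the result starts from $u$. Then the left hand side of (F) equals $1$:
\begin{itemize}
\item If $Q_\jj$ is a vertex, all factors are trivial.
\item If $Q_\jj$ is an edge, the two slabs cancel.
\item If $Q_\jj$ is a 2-face, we use the equation in (2.3).
\end{itemize}
So Proposition (3.4) gives existence.

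Two solutions that agree modulo $I$ differ by factors $1+\sum_rc_{w,r}\chi^r$ with $c_{w,r}\in I$. For each $r$, the cochain $\nu_w\otimes c_{w,r}$ is a cocycle to which Lemma (3.2) applies. This gives uniqueness.\qed

\neu{3.6}
We call a diagram {\em admissible} if it has no poles and if its incoming coefficients $c_r(f_w)$ with $r\in S_Q$ vanish.

{\bf Lemma:} {\em
\begin{itemize}
\item[(1)] The consistent admissible diagrams are exactly the $\D(u)$ with $u\in\CM(A)$.
\item[(2)] For $\bar u\in\CM(A/I)$, the diagram $\D(\bar u)$ lifts to an admissible diagram over $A$. The defect of any such lift satisfies $o_r(\jj)=0$ for $r\in S_Q$ and $\bar r\in\jj$.
\end{itemize}}

{\bf Proof:} Write $f_w=f_w^+f_w^-$, where $f_w^+$ collects the factors $1-c_r\chi^r$ with $r(Q_w)\geq0$. Then $f_w^+$ is a unit in $A[S_{Q_w}]$. So $f_w$ has no poles if and only if $f_w^-$ has none.

(1) The diagrams $\D(u)$ are clearly admissible. Conversely, let $\D$ be consistent and admissible. If $w$ is not a slab, then $f_w^-=1$, and hence $[f_w]_w=1$.

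If two slabs $w,w'\subseteq\tau_e$ share a joint $\jj$, then (F) gives $[f_w]_\jj=[f_{w'}]_\jj$. The slabs in $\tau_e$ that contain a given $m$ are connected through such joints containing $m$. So their incoming coefficients fit together to a function $u_e$. Finally, (F) at the joints in $\tau_\eps$ gives the equation in (2.3).

(2) Lift $f_w^-$ by lifting its non-zero coefficients, and lift $f_w^+$ by lifting its non-zero $c_r$. For the last assertion apply $[\ \,]_{S_Q}$ to (F).\qed

\section{A flat family over $\CM$}

\neu{4.1}
For a vertex $v$ let $B_v:=A[S_v]=A[v^\perp][t]\subset K$. In a diagram without poles, the crossings with $Q_w=v$ preserve $B_v$. An automorphism $1+\xi$ fixing $t$ preserves $B_v$ if and only if $\xi_r=0$ for $r(v)<0$.

Let $e=[v,v']$ be an edge. We call an $A[t^{\pm1}]$-automorphism $\phi\equiv1\bmod\m$ of $K$ {\em good} if $B_v\cap\phi B_{v'}$ contains a lift of every $\chi^s$ with $s\in S_e$. This property is kept under left multiplication by the stabilizer of $B_v$ and under right multiplication by that of $B_{v'}$.

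{\bf Lemma:} {\em
\begin{itemize}
\item[(1)] The crossing of a slab without poles, from $\tau_v$ to $\tau_{v'}$, is good.
\item[(2)] If $\phi$ is good, then $K/(B_v+\phi B_{v'})$ is a free $A$-module. The $\chi^s$ with $s<0$ on $e$ form a basis.
\item[(3)] Let $\phi$ and $(1+\xi)\phi$ be good, and let $r<0$ on $e$. Then $\xi_r\in d^e\otimes I$. Moreover, $\xi_r=0$ unless $r$ is constant and $\geq-\ell(e)$ on $e$.
\end{itemize}}

{\bf Proof:} Put $\ell=\ell(e)$. Let $x$ be a monomial whose exponent has the values $0,\ell$ at $v,v'$, and let $y:=t^\ell/x$. Then $x,y,t$ generate $A[S_e]$ over $A[e^\perp]$. Moreover, $x$ is a unit in $B_v$, and $y$ is a unit in $B_{v'}$.

(1) Here $\nu_w=-d^e$, so $x\cdot\theta(y)=t^\ell f_w$. This element lies in $A[e^\perp][t]$, and $\theta$ fixes that ring. So $x$ and $\theta(y)$ belong to both $B_v$ and $\theta B_{v'}$.

(2) Take the given lifts for $s\in S_e$, the elements $\phi(\chi^s)$ for $s\in S_{v'}\setminus S_e$, and the $\chi^s$ for all other $s$. They form a basis of $K$ that contains bases of $B_v$ and of $\phi B_{v'}$.

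(3) For $s\in S_e$ there is a lift $b\in\phi B_{v'}$ of $\chi^s$ with $(1+\xi)b\in B_v$. Hence $\xi(\chi^s)=\xi(b)\in B_v+\phi B_{v'}$. By (2), $\langle\xi_r,\bar s\rangle=0$ whenever $r+s<0$ on $e$.

Taking $s\in e^\perp$ gives $\xi_r\in d^e\otimes I$. If $r(v')<-\ell$ or $r(v)<-\ell$, we may take the exponent of $x$ or of $y$, and we get $\xi_r=0$. Otherwise both values lie in $[-\ell,-1]$. They are congruent modulo $\ell$, hence equal.\qed

\neu{4.2}
From here to the end of \S5, $A$ is a local Artin $\Lambda$-algebra with residue field $k$ and maximal ideal $\m$.

Let $u\in\CM(A)$, and choose the $g_\tau$ for $\D(u)$. For $\tau\subseteq\tau_v$, the {\em chart} $\CB_v:=g_\tau B_v$ depends on $v$ only. We define
\[
B(u):=\bigcap_v\CB_v\ \subset\ K .
\]
{\bf Theorem:} {\em $B(u)$ is flat over $A$, it contains $t$, and $B(u)\otimes_Ak=k[S_Q]$. Its rings of functions on $U_v$ and on the torus are $\CB_v$ and $K$. The construction commutes with base change.}

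{\bf Proof:} $B(u)$ is the kernel of the first map in the complex
\[
K\stackrel{d}{\longrightarrow}\bigoplus_vK/\CB_v\longrightarrow\bigoplus_{e=[v,v']}K/(\CB_v+\CB_{v'}).
\]
By Lemma (4.1) all terms are free. Modulo $\m$, the part of degree $r$ is the augmented cochain complex of the graph on the vertices with $r<0$. This graph is connected or empty. So modulo $\m$ the complex is exact in the middle, and the kernel of $d$ is $k[S_Q]$.

A map of free $A$-modules that is injective modulo $\m$ is split injective. Let $K'$ be spanned by the $\chi^s$ with $s\notin S_Q$. Then $d$ embeds $K'$ as a direct summand, and the second map is injective on a complement of $dK'$. Hence $dK=dK'$, and $K=B(u)\oplus K'$. This proves the first sentence.

The remaining assertions concern maps of flat $A$-algebras that are isomorphisms modulo $\m$. Such maps are isomorphisms.\qed

\section{Versality}

\neu{5.1}
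A deformation of $(Y,t)$ is a deformation $B$ of $k[S_Q]$ together with a lift of $t$.

Let $-a_{e,m}$ denote the coefficient of $z_m/t$ in $u_e$. For each $m\in M$ such that $Q_m$ has an edge whose length is non-zero in $k$, choose one such edge $e(m)$. Let $\bar\CM\subseteq\CM$ be given by the equations $a_{e(m),m}=0$.

{\bf Theorem:} {\em The map $u\mapsto(B(u),t)$ from $\CM$ to $\operatorname{Def}_{(Y,t)}$ is formally smooth and bijective on tangent spaces. The same holds for the map $u\mapsto B(u)$ from $\bar\CM$ to $\operatorname{Def}_Y$.}

This is Theorem A. It is a consequence of the following statement.

{\bf Proposition:} {\em Let $\bar u\in\CM(A/I)$. Let $(B,t)$ be a deformation over $A$, together with an isomorphism of its reduction with $(B(\bar u),t)$.
\begin{itemize}
\item[(1)] There is exactly one lift $u\in\CM(A)$ of $\bar u$ such that this isomorphism lifts to $(B,t)\cong(B(u),t)$.
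\item[(2)] Replacing $t$ by $t+h$ with $h\in I[S_Q]$ replaces $u_e$ by $u_e-\ell(e)\,h|_e/t$.
\end{itemize}}

Indeed, (1) gives the claim about $\CM$. If only $B$ is given, we choose any lift of $t$. By (2) it can be changed so that $u\in\bar\CM(A)$, and the resulting $u$ is unique. This gives the claim about $\bar\CM$. We prove the proposition in (5.2)--(5.4).

\neu{5.2}
We first compare $B$ with a diagram. By lifting the monomials of a basis of $M$, we identify $B[1/t]$ with $K$ over $A[t^{\pm1}]$, extending the identification given modulo $I$. Let $\CB_v\subset K$ be the ring of functions of the deformation on $U_v$.

Since $B_v$ is a Laurent polynomial ring over $A[t]$, we can lift the $g_\tau$ of $\D(\bar u)$ in such a way that $g_\tau B_v=\CB_v$ for $\tau\subseteq\tau_v$. Across a wall with $Q_w=v$, the automorphism $g_\tau^{-1}g_{\tau'}$ preserves $B_v$. Across a slab it is good, because the functions on $U_e$ lie in $\CB_v\cap\CB_{v'}$.

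Choose an admissible lift of $\D(\bar u)$, and define $\xi$ by (D). Let $r<0$ on $Q_w$. By (4.1), either $\xi_{w,r}=0$, or $w$ is a slab and $\xi_{w,r}$ can be cancelled by a factor $1+c\chi^r$ of $f_w$ that creates no pole. After these corrections the diagram is still admissible, and
\[
\xi_{w,r}=0\quad\text{whenever }r<0\text{ on }Q_w .
\tag{$*$}
\]

\neu{5.3}
Next we make the diagram consistent. By $(*)$ we have $o_r(\jj)=0$ whenever $r<0$ on $Q_\jj$. If $\bar r\in\jj$, then either $r<0$ on $Q_\jj$ or $r\in S_Q$. In the second case $o_r(\jj)=0$ by Lemma (3.6). So Proposition (3.4) applies.

It inserts a factor $1+c\chi^r$ on $\jj-\R_{\geq0}\bar r$ only if $r(v_0)\geq0$ for some $v_0\in Q_\jj$. By (C), all walls in this cone have $r(Q_w)\geq0$. Hence no pole appears, and $(*)$ remains true. By Lemma (3.6), the new diagram is $\D(u)$ for a lift $u\in\CM(A)$ of $\bar u$.

Now $\xi$ is a cocycle, so $\xi_w=x_{\tau'}-x_\tau$ for some 0-cochain $x$. The automorphisms $g_\tau(1+x_\tau)$ belong to $\D(u)$.

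By $(*)$ and the connectedness noted in (2.1), $x_{\tau,r}$ takes one and the same value on all chambers with $r(Q_\tau)<0$. We subtract this value from $x_{\tau,r}$ for every $\tau$. Then $1+x_\tau$ preserves $B_v$ for $\tau\subseteq\tau_v$, so the charts of $B(u)$ are the given rings $\CB_v$. The inclusion $B\subseteq B(u)$ is an isomorphism modulo $\m$, hence an equality.

\neu{5.4}
Let $u'$ be a second lift as in (1). The isomorphism $B(u)\cong B(u')$ extends to $K$. So we may assume that the two systems $g_\tau$, $g'_\tau$ agree modulo $I$ and have the same charts. Then $g'_\tau=g_\tau(1+x_\tau)$ with $x_{\tau,r}=0$ for $r(Q_\tau)<0$. Hence $f'_w-f_w$ has no exponent with $r(Q_w)<0$, and $u'=u$.

For (2), put $\tilde v:=(v,1)\in N\oplus\Z$. The central automorphism $\iota_v=1+(h/t)\partial_{\tilde v}$ preserves $B_v$ and sends $t$ to $t+h$. Fix a vertex $v_0$. For the pair $(B,t+h)$ we can use $\iota_{v_0}^{-1}g_\tau\iota_v$ in place of $g_\tau$.

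Across a slab in $\tau_e$, this multiplies $g_\tau^{-1}g_{\tau'}$ by $1-\ell(e)(h/t)\partial_{\nu_w}$. The part of $h/t$ with exponents negative on $e$ is $h|_e/t$. So the corrections of (5.2) add $-\ell(e)\,h|_e/t$ to $f_w$, and (5.3) does not change incoming coefficients. This proves the proposition.\qed

\section{The obstructions at a 2-face}

\neu{6.1}
In \S\S6--8 all edges are primitive. We fix a 2-face $\eps$ with vertices $v_1,\dots,v_q$ and edges $e_i=[v_i,v_{i+1}]$, indices modulo $q$.

Write the left hand side of (M) as $1+\sum_{j\geq1}\gamma_{\eps,j}(\underline t)\,t^{-j}$, using the standard basis of $M$. Then $\gamma_{\eps,j}$ is a vector of integral forms of degree $j$. For $j\geq2$, its value on a tuple with coefficients in $\m$ depends on that tuple modulo $I$ only.

For a vertex or an edge $G\subset\eps$, let $H_G$ be the group of $A[\eps^\perp]$-automorphisms of $K$ that are trivial modulo $\m$ and preserve $A[S_G]$. They need not fix $t$. We have $H_{e_i}=H_{v_i}\cap H_{v_{i+1}}$. The ring $A[S_G]$ is a polynomial ring over $A[\eps^\perp]$ in three variables, some of them inverted. So elements of $H_G$ lift from $A/I$ to $A$.

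Let $\tilde L\subset N\oplus\Z$ be the annihilator of $\eps^\perp$. Then $1+\xi\in H_v$ if and only if $\xi_r\in T_v(r)\otimes I$ for all $r$, where
\[
T_v(r):=\begin{cases}\tilde L&\text{if }r(v)\geq0,\\ \Z\tilde v&\text{if }r(v)=-1,\\ 0&\text{if }r(v)\leq-2.\end{cases}
\]

For $b\in\m[\eps^\perp]$, let $\lambda_v(b)\in H_v$ fix $A[v^\perp]$ and send $t$ to $t+b$. Explicitly, $\chi^s\mapsto\chi^s(1+b/t)^{s(v)}$. These automorphisms are additive in $b$, and
\[
\lambda_v(-b)\,\lambda_{v'}(b)=\theta(v-v',\,1-b/t).
\tag{T}
\]

{\bf Definition:} {\em Let $h_i\in H_{v_i}$. A tuple $\beta\in\m[\eps^\perp]^q$ is a {\em normal form} of $(h_i)$ if there are $\phi_i\in H_{e_i}$ with
\[
\phi_{i-1}^{-1}h_i\phi_i=\lambda_{v_i}(\beta_{i-1}-\beta_i)\quad\text{for all }i.
\]}

\neu{6.2}
{\bf Lemma:} {\em Let $h_i\in H_{v_i}$ satisfy $h_1\cdots h_q=1+o$ with $o_r\in N\otimes I$. Let $\beta\in\m[\eps^\perp]^q$ be a normal form modulo $I$.
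\begin{itemize}
\item[(1)] If $r$ is not constant on $\eps$, then $o_r\in\sum_iT_{v_i}(r)\otimes I$.
\item[(2)] For $j\geq2$, we have $\gamma_{\eps,j}(\beta)=0$ if and only if $o_r=0$ for all $r$ with constant value $-j$ on $\eps$.
\item[(3)] If $o=0$, then some $\beta'\equiv\beta\bmod I$ is a normal form, and every normal form satisfies {\rm(M)}.
\end{itemize}}

{\bf Proof:} Lift the $\phi_i$, and replace $h_i$ by $\phi_{i-1}^{-1}h_i\phi_i$. The product is central, so it does not change. Now
\[
h_i=\lambda_{v_i}(\beta_{i-1}-\beta_i)\,(1+\xi_i),\qquad1+\xi_i\in H_{v_i}.
\]
Thus $\prod_i\lambda_{v_i}(\beta_{i-1}-\beta_i)=1+\mu$, where $o=\mu+\sum_i\xi_i$.

By (T), $1+\mu$ is conjugate, and hence equal, to the product of the commuting automorphisms $\theta(v_i-v_{i+1},1-\beta_i/t)$. So up to sign, $\mu$ is given by $\sum_j\gamma_{\eps,j}(\beta)t^{-j}$. This proves (1), (2) and the last claim of (3).

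Let $o=0$. We remove the $\xi_{i,r}$ for each $r$ separately. If $r$ is constant and $\leq-2$ on $\eps$, they vanish already.

If $r$ has the constant value $-1$, then $\xi_{i,r}=\tilde v_i\otimes c_i$. Pairing with $R^*$ gives $\sum c_i=0$. So $c_i=b_{i-1}-b_i$ with $b_i\in I$, and we add $b_i\chi^{r+R^*}$ to $\beta_i$.

For all other $r$ we have $\sum_i\xi_{i,r}=0$, and there are two cases.
\begin{itemize}
\item Suppose $r<0$ on $\eps$. Then $r=-1$ holds at most at the two ends of one edge. The corresponding $\tilde v_i$ are part of a lattice basis, so all $\xi_{i,r}$ vanish.
\item Otherwise the vertices with $r\geq0$ form a non-empty arc, and each vertex with $r=-1$ is adjacent to it. After renumbering, the vertices with $r\geq-1$ are $v_1,\dots,v_j$. Only $v_1$ and $v_j$ can have $r=-1$, and each of the edges $e_1,\dots,e_{j-1}$ has an end with $r\geq0$. So for $i<j$ the element
\[
\xi_{1,r}+\dots+\xi_{i,r}=-(\xi_{i+1,r}+\dots+\xi_{j,r})
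\]
lies in both $T_{v_i}(r)\otimes I$ and $T_{v_{i+1}}(r)\otimes I$. Correcting the $\phi_i$ by these elements removes all $\xi_{i,r}$.\qed
\end{itemize}

\neu{6.3}
Take a diagram without poles and a joint $\jj\subseteq\tau_\eps$. The product around $\jj$ is $\prod_i\rho_i\theta_i$. Here $\rho_i\in H_{v_i}$ collects the walls inside $\tau_{v_i}$, and $\theta_i=\theta(v_i-v_{i+1},f_i)$ crosses the slab in $\tau_{e_i}$.

Let $\kappa_i\in H_{v_i}$ fix $A[v_i^\perp]$ and send $t$ to $tf_i\in A[e_i^\perp][t]$. Then $\theta_i^{-1}\kappa_i$ fixes $A[v_{i+1}^\perp]$ and also sends $t$ to $tf_i$. So $\kappa_i^{-1}\theta_i\in H_{v_{i+1}}$. We put
\[
h_i:=(\kappa_{i-1}^{-1}\theta_{i-1})\,\rho_i\,\kappa_i\in H_{v_i}.
\]
The product of the $h_i$ is conjugate to the product around $\jj$. So if the diagram is consistent modulo $I$, it is $1+o(\jj)$.

By a normal form of the diagram at $\jj$ we mean a normal form of $(h_i)$. By Lemma (6.2) and induction, a consistent diagram without poles has one at every joint in $\tau_\eps$.

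{\bf Example:} In (2.6)(ii), take $I=\m$ and $\beta=0$. The part of $h_i$ with $r|_\eps=-1$ is $(a_{e_{i-1}}|_\eps-a_{e_i}|_\eps)\,t^{-1}\partial_{\tilde v_i}$, and the $\phi_i$ have no such part. So the normal forms are $\beta_i=a_{e_i}|_\eps$, up to a common summand.

\neu{6.4}
{\bf Proposition:} {\em Let $\D$ have no poles and be consistent modulo $I$. If $o_r(\jj)\neq0$, then one of the following holds.
\begin{itemize}
\item[(i)] $r\geq0$ at some vertex of $Q_\jj$.
\item[(ii)] $r=-1$ on an edge of $Q_\jj$.
\item[(iii)] $Q_\jj$ is a 2-face $\eps$, and $r$ is constant and $\leq-2$ on $\eps$.
\end{itemize}
In case (iii), $o_r(\jj)$ is the same for all joints $\jj\subseteq\tau_\eps$.}

{\bf Proof:} If $Q_\jj=v$ is a vertex, the product around $\jj$ preserves $B_v$, and (i) holds. If $Q_\jj$ is an edge, the two ways around $\jj$ from $\tau_v$ to $\tau_{v'}$ give good automorphisms. So Lemma (4.1)(3) gives (i) or (ii).

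Let $Q_\jj=\eps$ be a 2-face, and suppose that none of the three cases holds. Then $r$ is negative and not constant on $\eps$, and it equals $-1$ at no more than one vertex $v$. By Lemma (6.2)(1), $o_r(\jj)$ is zero or lies in $\tilde v\otimes I$. It also lies in $N\otimes I$, so it is zero.

For the last claim, consider a cone of codimension three that meets the relative interior of $\tau_\eps$. Exactly two of the joints containing it lie in $\tau_\eps$. On the others $o_r$ vanishes by what we have just shown. The cocycle condition finishes the proof.\qed

\section{The equations of the base space}

\neu{7.1}
The linear space of (1.3) is the functor
\[
\VV(A):=\Bigl\{a=(a_e)\ \Big|\ a_e\in\m[\tau_e],\ \sum_{e\subset\eps}\eps_ed^e\otimes a_e|_\eps=0\text{ for every 2-face }\eps\Bigr\}.
\]
For $u\in\CM(A)$, the expansion $u_e=1-a_e/t+\dots$ defines a point $a(u)\in\VV(A)$.

In each $\tau_\eps$ we fix a point $p_\eps$ that lies in no rational subspace of smaller dimension. The normal forms at the joint containing $p_\eps$ do not depend on the fan used.

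{\bf Proposition:} {\em Let $\bar u\in\CM(A/I)$, and let $a\in\VV(A)$ lift $a(\bar u)$. For each $\eps$, let $\beta_\eps$ be a tuple over $A$ that lifts a normal form of $\D(\bar u)$ at $p_\eps$. Then $\bar u$ has at most one lift $u\in\CM(A)$ with $a(u)=a$. Such a lift exists if and only if $\gamma_{\eps,j}(\beta_\eps)=0$ for all $\eps$ and all $j\geq2$.}

{\bf Proof:} The wall functions of two lifts differ by terms with coefficients in $I$ and with $r(Q_w)\geq-1$. So the $c_r$ with $r(Q_w)\leq-2$ agree, which gives uniqueness. The equations are necessary by Lemma (6.2)(2).

Assume that they hold. On a slab in $\tau_e$, the absence of poles means that $f_w^-=1-b_w/t$ with $b_w\in\m[e^\perp]$. The coefficients of $b_w$ are the $c_r(f_w)$ with $r(e)=-1$. So we can choose an admissible lift of $\D(\bar u)$ whose incoming coefficients with $\min_Qr=-1$ are those prescribed by $a$. For its defect, case (iii) of Proposition (6.4) does not occur at $p_\eps$, by Lemma (6.2)(2). Hence it does not occur at all.

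We check that $o_r(\jj)=0$ if $\bar r\in\jj$. In this situation $r$ has the constant value $\min_Qr$ on $Q_\jj$.
\begin{itemize}
\item If this value is $\geq0$, we use Lemma (3.6).
\item If it is $\leq-2$, we use Proposition (6.4).
\item If it is $-1$, then $r$ is primitive, and (F) gives $o_r(\jj)=-\sum_{w\supset\jj}\nu_w\otimes c_r(f_w)$. This vanishes because $a\in\VV(A)$.
\end{itemize}
So Proposition (3.4) applies, and it remains to see that it creates no pole.

Let $w$ be a wall in an inserted cone $\jj-\R_{\geq0}\bar r$. In case (i), (C) gives $r(Q_w)\geq0$. In case (ii), with $r=-1$ on the edge $e$, it gives $r(Q_w)\geq-1$, and equality forces $e\subseteq Q_w$. Then $w$ is a slab, where the value $-1$ is allowed. By Lemma (3.6), we have found $\D(u)$ for a lift $u\in\CM(A)$ with $a(u)=a$.\qed

\neu{7.2}
We now construct the series of Theorem B. Let $P$ be the polynomial ring over $\Z$ in the $a_{e,m}$, modulo the linear equations of $\VV$. Give $a_{e,m}$ the weight $1+\sum_i|m_i|$, and let $P_i$ be the quotient of $P$ by everything of weight $>i$. Each $P_i$ is a test ring, and $P_{i+1}\to P_i$ has a small kernel. Every point of $\VV(A)$ comes from some $P_i$.

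By induction on $i$ we define tuples $\beta_\eps$ over $P_i$. Let $A_i$ be the quotient of $P_i$ by the coefficients of all $\gamma_{\eps,j}(\beta_\eps)$ with $j\geq2$. Along with the tuples we define $u_i\in\CM(A_i)$ such that
\begin{itemize}
\item $a(u_i)$ is the tautological point, and
\item $\beta_\eps$ becomes over $A_i$ a normal form of $\D(u_i)$ at $p_\eps$.
\end{itemize}
We start with $\beta_\eps=0$ over $P_0=\Z$. For the inductive step, lift the $\beta_\eps$ to $P_{i+1}$. The ring $A_{i+1}$ does not depend on the lifts, and $A_{i+1}\to A_i$ has a small kernel. Proposition (7.1) provides $u_{i+1}$. Then Lemma (6.2)(3) corrects the lifts, in weight $i+1$, to normal forms.

In the limit we obtain series $\beta_{\eps,e}(a)$ with integral coefficients. On each point of $\VV(A)$ they are finite sums in $\m[\eps^\perp]$.

Since $\sum_e\eps_ed^e=0$, equation (M) can be written as $\prod(t-t_e)^{\eps_ed^e}=1$. So it is not affected by adding a common summand to all $t_e$, and neither is the notion of normal form. We use this freedom to arrange $\beta_{\eps,e}=a_e|_\eps$ for one edge $e$ of each $\eps$. By the example in (6.3), $\beta_{\eps,e}$ then has the linear term $a_e|_\eps$ for every $e$.

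{\bf Remark:} Grade $P$ by $\tM$ so that $a_{e,m}z_m/t$ has degree zero. Each step above solves linear problems for one exponent at a time, so all choices can be made homogeneous. Then the coefficient of $\chi^s$ in $\beta_{\eps,e}$ has degree $R^*-s$.

\neu{7.3}
{\bf Proof of Theorem B:} By Proposition (7.1) and induction, the map $u\mapsto a(u)$ is injective.

Suppose that $a\in\VV(A)$ satisfies $\gamma_{\eps,j}(\beta_\eps(a))=0$ for all $\eps$ and all $j\geq2$. Then $a$ comes from some $A_i$. The image $u$ of $u_i$ satisfies $a(u)=a$, and the $\beta_\eps(a)$ are normal forms of $\D(u)$. In particular, they satisfy all of (M), including the equation for $j=1$.

Conversely, let $a=a(u)$ with $u\in\CM(A)$. By induction, the equations hold modulo $I$. By the previous paragraph and injectivity, the $\beta_\eps(a)$ are normal forms of $\D(u)$ modulo $I$. Now Proposition (7.1) shows that the equations hold over $A$.\qed

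\section{Three special cases}

\neu{8.1}
{\bf Theorem:} {\em Let $Y$ have an isolated singularity. If $n=2$, then for all $k$ and $\Lambda$ the miniversal base of $Y$ is the completion at the origin of
\[
\bigl(\CM^0(Q)\cap\{t_{e(0)}=0\}\bigr)\otimes_\Z\Lambda .
\]
The underlying reduced scheme of $\CM^0(Q)$ is a union of linear spaces over $\Z$, one for each maximal decomposition of $Q$ into a Minkowski sum of lattice polytopes. If $n\geq3$, the miniversal base is $\operatorname{Spf}\Lambda$.}

{\bf Proof:} Let $n=2$. For $m\neq0$ the face $Q_m$ has at most one edge. So on $\bar\CM$ each $a_e$ is a constant $t_e$.

We claim that $u_e=1-t_e/t$. Suppose that this holds modulo $I$. Then (2.6)(i) shows that $f_w^-=1-b_w/t$ with $b_w\equiv t_e\bmod I$ on each slab in $\tau_e$. So $c_r(f_w)=0$ for $r(e)\leq-2$, which proves the claim. Now (2.6)(i) identifies $\bar\CM$.

Over a field, (M) says that for each value $c$ the oriented edges with $t_e=c$ add up to zero. Such partitions of the edges are the lattice Minkowski decompositions of $Q$.

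If $n\geq3$, all 2-faces are unimodular triangles. The linear equations make $a_{e,m}$ independent of $e\subseteq Q_m$. So $a=0$ on $\bar\CM$.\qed

\neu{8.2}
{\bf Theorem:} {\em For a polytope with primitive edges, the following are equivalent.
\begin{itemize}
\item[(1)] $\operatorname{Def}_Y$ is formally smooth over $\Lambda$.
\item[(2)] $\operatorname{Def}_Y$ is formally smooth on $k$-algebras.
\item[(3)] Every 2-face is a triangle or a parallelogram, and its edge vectors span a plane in $N\otimes k$.
\end{itemize}
In particular, terminal toric Gorenstein singularities are unobstructed for all $k$ and $\Lambda$.}

{\bf Proof:} By Theorem A we may replace $\operatorname{Def}_Y$ by $\CM$. Clearly (1) implies (2).

Assume (3). Over $\Lambda$, the equation $\gamma_{\eps,1}=0$ says that the $t_e$ agree on all three edges of a triangle, and on opposite edges of a parallelogram. These equalities imply (M). So both $\VV$ and $\CM^0(\eps)$ are defined by equating coordinates. Hence $a(\bar u)$ lifts to $\VV(A)$, and normal forms lift to solutions of (M). Proposition (7.1) gives (1).

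Assume (2). Let $\eps$ be a $q$-gon, and let $V\subseteq k^q$ be defined by $\gamma_{\eps,1}=0$. Choose $m$ with $Q_m=\eps$. Over the first order neighbourhood of $0\in V$, put $a_e=t_ez_m$ for $e\subset\eps$, and $a_e=0$ otherwise.

This point of $\CM$ extends to all orders. The term of lowest order in $\gamma_{\eps,j}(\beta_\eps)$ is $\gamma_{\eps,j}(\underline t)z_m^j$. So (M) holds identically on $V$. By (8.1), $V$ belongs to a partition of the edges into $\dim V\geq q-2$ parts with sum zero. Each part has at least two elements. Hence $\eps$ is a triangle or a parallelogram, and $\dim V=q-2$. This is (3).

Finally, $Y$ is terminal when the vertices are the only lattice points of $Q$. Then all 2-faces are unimodular triangles or unit squares.\qed

\neu{8.3}
Let $n=3$. For a facet $\eps$, let $\bar\CM^0(\eps)\subset\CM^0(\eps)$ be obtained by setting one coordinate to zero. Let $\operatorname{Arc}(\eps)$ be its formal scheme of arcs through the origin. Its $A$-points are the points of $\bar\CM^0(\eps)$ with coordinates in $x\,\m[x]$.

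{\bf Theorem:} {\em Let $Q$ be a 3-polytope with primitive edges and an interior lattice point. Suppose that over $k$ the equations $\sum_e\eps_et_ed^e=0$, for all facets $\eps$, have only constant solutions. Then the miniversal base of $Y$ over $k$ is $\prod_\eps\operatorname{Arc}(\eps)$.}

{\bf Proof:} Write $k[\tau_\eps]=k[x_\eps]$. For each facet, use one and the same edge in the definition of $\bar\CM^0(\eps)$, as $e(m)$ for $0\neq m\in\tau_\eps$, and in the normalization of (7.2).

On $\bar\CM$, the coordinate $a_{e,m}$ vanishes unless $Q_m$ is a facet. So the linear equations leave independent tuples $a|_\eps$, with entries in $x_\eps\m[x_\eps]$, in the tangent spaces of the $\bar\CM^0(\eps)$.

Let $v$ be an interior lattice point. The degree of each remaining coordinate is $\leq0$ at $v$. By the remark in (7.2), each exponent $s$ of $\beta_{\eps,e}$ has $s(v)\geq1$. This means that $\beta_{\eps,e}\in x_\eps\m[x_\eps]$. So $\beta$ maps $\bar\CM$ to $\prod\operatorname{Arc}(\eps)$. It is injective because its linear term is the identity.

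For surjectivity, let $\beta'$ be an $A$-point of the product that lies in the image modulo $I$. Lift its preimage to a solution $a$ of the linear equations. By Proposition (7.1), $a$ belongs to $\bar\CM(A)$. The difference $\beta'-\beta(a)$ has coefficients in $I$ and solves the linear equations. Adding it to $a$ gives a preimage of $\beta'$.\qed

\section{Further examples}

\neu{9.1}
{\em Power sums do not suffice.} The quadrangle of \cite[\S9]{Al} has the edges $(1,0)$, $(1,2)$, $(-2,-1)$, $(0,-1)$. Equation (M) reads
\[
(t-t_1)(t-t_2)=(t-t_3)^2,\qquad(t-t_2)^2=(t-t_3)(t-t_4).
\]
With $t_3=0$ we get $t_1=-t_2$, $t_4=2t_2$ and $t_2^2=0$. So the base ring is $\Lambda[t_2]/(t_2^2)$ in every characteristic. On the line given by the linear equations, all power sums are divisible by $2$. In characteristic two they would define the whole line.

Next take the triangle with the edges $(-b,c)$, $(1,0)$, $(b-1,-c)$, where $b$ and $b-1$ are prime to $c$. It gives an isolated cyclic quotient singularity of order $c$. With $t_3=0$, equation (M) becomes
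\[
1-t_2/t=(1-t_1/t)^b,\qquad(1-t_1/t)^c=1 .
\]
If the characteristic divides $c$, it is odd, and $\binom b2$ is a unit. In all cases the base ring is $\Lambda[t_1]/(t_1^2,\,ct_1)$. This agrees with \cite{LMM}.

\neu{9.2}
{\em The higher terms of $\beta$ are needed.} We return to the prism of (2.6)(iii), over any field $k$. For the hexagon and for the squares, (M) amounts to linear and quadratic forms. So the equations of Theorem B with $a_e|_\eps$ in place of $\beta_{\eps,e}$ define a quadratic cone. On such a cone, a tangent vector that extends to second order extends to all orders. We show that $\CM$ does not have this property. Hence it is not even abstractly isomorphic to that cone.

Over $k[\alpha]/(\alpha^3)$, the diagram of (2.6)(iii) is admissible. So it is a second order extension of a tangent vector. Suppose that this tangent vector extends to some $u$ over $k[\alpha]/(\alpha^4)$.

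Let $\eps=Q_6\times\{0\}$. On the six slabs of $\D(u)$ at the ray $\tau_\eps$, write $f_w^-=1-b_i/t$. Then $b_i\equiv\alpha\sigma_ix\bmod\alpha^2$.

Consider $\chi^r=1/(xt)$. We have $r(Q_w)=-2$ on the walls containing $\bar r$. Modulo $\alpha^3$, the diagram $\D(u)$ and that of (2.6)(iii) are two consistent lifts, without poles, of the same first order diagram. Their difference in degree $r$ is a cocycle that vanishes on these walls. By Lemma (3.2) it is zero. So $x^{-1}$ has the coefficient $-\alpha^2\sigma'_i$ in $b_i$, modulo $\alpha^3$.

Now $c_{-2R^*}(1-b_i/t)$ is the sum, over all pairs of mutually inverse monomials $\neq1$, of the products of their coefficients in $b_i$. It equals $-\alpha^3\sigma_i\sigma'_i$. Moreover, $c_{-R^*}(1-b_i/t)$ is divisible by $\alpha^2$. So the part of (F) on the ray of $-R^*$ requires
\[
0=\alpha^3\sum_i\sigma_i\sigma'_i\,d^i=\alpha^3d^1,
\]
which is false.

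\neu{9.3}
{\em Primitive edges are needed.} Let $d=(0,1,1)$, $d'=(-1,1,-1)$, and
\[
Q:=\operatorname{conv}\{0,\,(2,0,0),\,(0,1,0)\}+[0,d]+[0,d'] .
\]
Among the five edge directions, only those of the triangle form a coplanar triple. So the facets are two copies of the triangle, unit squares, and $2\times1$ rectangles. They give the hypersurfaces $xy=z^2$, $xy=zw$ and $xy=z^2w^2$ in affine 4-space. Thus all $U_\eps$ are unobstructed. We show that the fourfold $Y$ is nevertheless obstructed, over any field.

Let $r(v)=v_2-2$ and $A=k[\alpha,\alpha']/(\alpha^2,\alpha'^2)$. Put $1-\alpha'/t$ on the plane $d^\perp$. On the plane $p_1=0$ put
\[
1+\alpha\chi^r\quad\text{where }\langle d,p\rangle>0,\qquad
1+\alpha\chi^r(1-\alpha'/t)\quad\text{where }\langle d,p\rangle<0 .
\]
This diagram is consistent.

The plane $d^\perp$ consists of slabs. For general $p$ with $p_1=0$ and $p_2>0$, the face $Q_p$ is an edge of length $2$, and $r(Q_p)\geq-2$. For $p_1=0$ and $p_2<0$, it is the sum of $(0,1,0)$ and at least one of $d,d'$, so $r(Q_p)\geq0$. Hence the diagram is admissible modulo $I=(\alpha\alpha')$, and it defines a point of $\CM(A/I)$.

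Consider a consistent lift without poles. The exponent $r-R^*$ has the value $-3$ on the walls containing $\bar r$, so it does not occur there. By Lemma (3.2), its coefficients agree everywhere with those of our diagram. In particular, the coefficient is $-\alpha\alpha'$ on the sector $p_1=0$, $p_3<p_2<0$. There $Q_p$ is the vertex $(0,2,1)$, at which $r-R^*$ has the value $-1$. This is a pole. So the point does not lift, and by Theorem A neither does the corresponding deformation of $Y$.

\end{document}
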